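# Localization and the Lifshitz law for alloy-type Schrödinger operators without monotonicity or symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a continuum alloy-type operator in dimension $d\ge2$ with a bounded, compactly supported single-site potential. We prove Anderson and strong dynamical localization at the bottom of the spectrum whenever the bounded coupling constants take at least three values. No sign condition, symmetry, small parameter or regularity of the distribution is needed. The statement is false for two values. We also determine the low-energy density of states in terms of a deterministic minimal-volume problem. The Lifshitz exponent need not be $d/2$.

## 1. Introduction

On $L^2(\mathbb R^d)$ let
$$H_\omega=-\Delta+W+\sum_{\gamma\in\mathbb Z^d}\sum_{i=1}^q\omega^{(i)}_\gamma V^{(i)}(\cdot-\gamma).$$
The usual alloy-type model is $q=1$. Allowing several couplings per site costs nothing. We assume:

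**(A)** $d\ge2$. The potential $W$ is real, bounded and $\mathbb Z^d$-periodic. The $V^{(i)}$ are real, bounded and compactly supported, and $V^{(1)}\ne0$. The couplings are i.i.d., and the support of their law $\mu$ is compact and contains at least three points.

Let $a,b$ be the minimum and maximum of $\operatorname{supp}\mu$. Let $E_-$ be the bottom of the almost sure spectrum and $N$ the integrated density of states. A *cell* is a cube $Q_x=x+[-\frac12,\frac12]^d$ with $x\in\mathbb Z^d$. We write $\|u\|_X$ for the norm in $L^2(X)$.

### Previous results

For single-site potentials of one sign, localization near $E_-$ was proved by Bourgain and Kenig [BK] for Bernoulli laws and by Germinet and Klein [GK] for general laws. The lattice analogue was recently completed by Li, Liu and Zhang [LLZ]. These proofs use monotonicity in the couplings twice: for the initial length scale estimate and for Sperner's lemma.

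For sign-changing potentials, Wegner estimates are known when $\mu$ has a sufficiently regular density [K1, HK, V]. To my knowledge, Lifshitz tails and localization at $E_-$ in $d\ge2$ were known only in two situations:

- In perturbative regimes, such as weak disorder [K2].
- Under reflection symmetry, for single-site potentials supported in one cell.

In the symmetric case, Klopp and Nakamura [KN1] obtained the exponent $d/2$, and localization for regular densities, provided the one-cell Neumann ground state energies for the couplings $a$ and $b$ differ. Their sequel [KN2] treats the remaining symmetric cases, with exponent $1/2$ in place of the expected $d/2$. For non-monotone lattice models at strong disorder, see [ETV, ESS].

### New results

**Theorem 1 (localization).** Assume (A). There are $\varepsilon_0,c,\zeta,C>0$ such that the following hold for $I_0=[E_-,E_-+\varepsilon_0]$.

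1. Almost surely the spectrum in $I_0$ is pure point, and each corresponding eigenfunction satisfies $\|\psi\|_{Q_x}\le C_\psi e^{-c|x|}$.
2. For all $x,y\in\mathbb Z^d$, with the supremum taken over Borel functions,
$$\mathbb E\sup_{|g|\le1}\big\|1_{Q_x}\,g(H_\omega)1_{I_0}(H_\omega)\,1_{Q_y}\big\|\le Ce^{-|x-y|^\zeta}.$$

A *configuration* is any $\omega$ with entries in $[a,b]$. Let $\mathcal E_\omega$ be the quadratic form of $H_\omega-E_-$. Define $v(\varepsilon)$ as the least number of cells whose union supports a nonzero $u\in H^1(\mathbb R^d)$ with $\mathcal E_\omega[u]\le\varepsilon\|u\|^2$ for some configuration $\omega$. Put $\mu_*(t)=\min\{\mu[a,a+t],\,\mu[b-t,b]\}$.

**Theorem 2 (Lifshitz law).** Assume (A). For small $\varepsilon>0$,
$$c\,v(C\varepsilon)\le-\log N(E_-+\varepsilon)\le C\,v(\varepsilon/2)\,|\log\mu_*(c\varepsilon)|,\tag{1.1}$$
$$c|\log\varepsilon|^d\le v(\varepsilon)\le C\varepsilon^{-d/2}.\tag{1.2}$$
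In particular, $N(E_-+\varepsilon)\le\exp(-c|\log\varepsilon|^d)$.

The *Lifshitz exponent* is $\lim_{\varepsilon\downarrow0}\log|\log N(E_-+\varepsilon)|/|\log\varepsilon|$.

**Theorem 3 (exponents and sharpness).** In (a) and (b), assume (A) and $\mu_*(t)\ge t^C$ for small $t$.

(a) Let $q=1$, let $V^{(1)}$ be supported in $Q_0$, and let $V^{(1)}$ and $W$ be even in each coordinate. Then the Lifshitz exponent is $d/2$.

(b) Let $W=0$, $[a,b]=[-1,1]$, $1\le q\le d$ and $V^{(i)}(x)=x_i1_{Q_0}(x)$. Then the Lifshitz exponent is $(d-q)/2$. If $q=d$ and $\mu$ has atoms at $\pm1$, then $-\log N(E_-+\varepsilon)\asymp|\log\varepsilon|^d$.

(c) For every two-point law $\mu$ there are $W$ and $V^{(1)}\neq0$, with $q=1$, for which Theorem 1(2) fails for every $\varepsilon_0>0$.

Thus the exponent $d/2$ fails already for $q=1$ and uniformly distributed couplings. I do not determine which two-point models localize, nor whether the extreme $v\asymp|\log\varepsilon|^d$ occurs with $q=1$.

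### Method

We never identify $E_-$ or a minimizing configuration. A coupling in the interior of $[a,b]$ can be moved in both directions without destroying the inequality $H_\omega\ge E_-$. This forces low-energy states to be small near that site (Lemma 3.1). A related one-cell convexity argument appears in [KN1].

For localization we use multiscale analysis with free sites and unique continuation, following [BK]. At a typical site the resolvent is locally positive, so an effective finite matrix depends concavely on the coupling at that site. A strictly concave function cannot take the same value at three points. This lets us remove resonant eigenvalues one at a time. Successive reduction of the number of resonances was used in a different setting by Imbrie [I].

## 2. Preliminaries

Constants $c,C>0$ depend only on the model. Functions are real unless stated otherwise. Write $V=V^{(1)}$, $V_\gamma=V(\cdot-\gamma)$ and $\omega_\gamma=\omega^{(1)}_\gamma$. Fix $r_0$ such that all $V^{(i)}$ are supported in $B(0,r_0)$. By (A), there is $\delta_0>0$ such that three independent samples of $\mu$ satisfy
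$$t_2-t_1\ge\delta_0,\qquad t_3-t_2\ge\delta_0\tag{2.1}$$
with positive probability.

For compactly supported $u$, the number $\langle u,H_\omega u\rangle$ is affine in finitely many couplings. It is therefore minimized with couplings in $\{a,b\}\subset\operatorname{supp}\mu$. Hence $H_\omega\ge E_-$ for **every** configuration.

**Tori.** Let $\ell$ be a large odd integer and $x\in\mathbb Z^d$. Extend the couplings with $|\gamma-x|_\infty<\ell/2$ periodically. Let $H_{x,\ell}$ be the resulting operator on $\mathbb T_\ell=\mathbb R^d/\ell\mathbb Z^d$. Its potential agrees with the original one on $B(x,\ell/3)$, and $H_{x,\ell}\ge E_-$ by Floquet theory. The same construction applies inside a larger torus.

We denote the $H^{-1}$ norm by $\|\cdot\|_{-1}$. For functions supported in a ball of radius $r_0$, these norms on $\mathbb R^d$ and on all large tori are uniformly equivalent.

**Standard facts.** We use Harnack's inequality, interior gradient bounds, generalized eigenfunction expansions and the existence of positive solutions at energies below or at the bottom of the spectrum; see [S]. Orthonormal eigenfunctions with eigenvalues at most $E_-+1$ satisfy $\sum_i|\psi_i(x)|^2\le C$, by the heat kernel bound.

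Let $A=-\Delta+U$ with $|U|\le C$, and let $\chi$ be a cutoff with bounded first and second derivatives. Caccioppoli's inequality gives
$$\|[\Delta,\chi]u\|\le C(\|u\|_\Sigma+\|Au\|_\Sigma),\tag{2.2}$$
where $\Sigma$, the *shell* of $\chi$, is the 1-neighbourhood of $\operatorname{supp}\nabla\chi$.

We need two unique continuation theorems.

**(UC)** ([BKl, §3], refining [BK].) Let $0<\rho\le1/24$, $J\ge2$ and $\Omega=B(x,8J)$. Let $\Theta\subset B(x,J)\setminus B(x,1)$ be a cell. If $\psi\in H^2(\Omega)$ and $\|\psi\|_\Theta>0$, then
$$\|\psi\|_{B(x,\rho)}+\|(-\Delta+U)\psi\|_\Omega\ \ge\ J^{-C\left(J^{4/3}+\log(\|\psi\|_\Omega/\|\psi\|_\Theta)\right)}\,\|\psi\|_\Theta,$$
where $C$ depends only on $d$, $\rho$ and $\|U\|_\infty$.

**(LM)** ([LM, Theorem 2.1].) Let $B$ be a ball and let $F\subset B$ have positive measure. Suppose $\operatorname{div}(\mathsf a\nabla u)=0$ in $3B$, with $\mathsf a$ Lipschitz and uniformly elliptic. Then
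$$\sup_B|u|\le C\big(\sup_F|u|\big)^\beta\big(\sup_{3B}|u|\big)^{1-\beta}.$$
Here $C$ and $\beta\in(0,1)$ depend only on $B$, $|F|$ and the ellipticity and Lipschitz constants.

**Lemma 2.1.** There is a ball $B_*=B(x_*,\rho)$, with $|x_*|\le r_0$ and $\rho\le1/24$, with the following property. Suppose $H_\omega\psi=E\psi$ on $B(0,r_0+2)$, where $|E-E_-|\le1$ and $\|\psi\|_{B(0,r_0+2)}\le1$. Then
$$\|V\psi\|_{-1}\ge c\,\|\psi\|_{B_*}^C.$$

*Proof.* Let $\eta_t$ be a standard mollifier. By Lebesgue differentiation, there are a set $F$ of positive measure and $t_0>0$ such that $|V*\eta_t|\ge c$ on $F$ for all $t<t_0$. Centre $B_*$ at a density point of $F$.

Put $\sigma=\sup_{F\cap B_*}|\psi|$. On $B(0,r_0+1)$ we have $|\psi|+|\nabla\psi|\le C$. Choose $x\in F\cap B_*$ with $|\psi(x)|\ge\sigma/2$. Test $V\psi$ against $\eta_t(x-\cdot)$, where $t$ is a small multiple of $\sigma$. The pairing has modulus at least $c\sigma$, and $\|\eta_t\|_{H^1}\le Ct^{-1-d/2}$. Thus $\|V\psi\|_{-1}\ge c\sigma^{2+d/2}$.

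If $\rho$ is small, the equation has a solution $h$ on $4B_*$ with $\frac12\le h\le2$, and $|\nabla h|\le C$ on $3B_*$. Since $\operatorname{div}(h^2\nabla(\psi/h))=0$, (LM) gives $\|\psi\|_{B_*}\le C\sigma^\beta$. ∎

## 3. Proof of Theorem 2

Put $\delta(\gamma)=\min(\omega_\gamma-a,\ b-\omega_\gamma)$.

**Lemma 3.1.** Let $\psi>0$ be the normalized ground state of $H_{0,L}$, with eigenvalue $E_-+\lambda$, where $\lambda\le1$. Then
$$\sum_\gamma\delta(\gamma)^2\,\psi(\gamma)^2\le C\lambda.$$

*Proof.* For any choice of signs, let $U=\sum_\gamma\pm\delta(\gamma)V_\gamma$. Both $H_{0,L}+U$ and $H_{0,L}-U$ come from configurations. Hence $|\langle u,Uu\rangle|\le\mathcal E_\omega[u]$ for all $u\in H^1(\mathbb T_L)$. By polarization,
$$|\langle u,U\psi\rangle|^2\le\mathcal E_\omega[u]\,\mathcal E_\omega[\psi]\le C\lambda\|u\|_{H^1}^2.$$
So $\|U\psi\|_{-1}^2\le C\lambda$. Averaging over the signs gives $\sum\delta(\gamma)^2\|V_\gamma\psi\|_{-1}^2\le C\lambda$. Finally, Lemma 2.1 and Harnack's inequality give $\|V_\gamma\psi\|_{-1}\ge c\psi(\gamma)$. ∎

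**Proposition 3.2.** There is an odd $K\ge3$ such that, for small $\varepsilon$ and every large odd multiple $L$ of $K$,
$$\mathbb P\big(\inf\sigma(H_{0,L})\le E_-+\varepsilon\big)\le CL^d\exp\big(-c\min\{v(C\varepsilon),L\}\big).$$

*Proof.* Tile $\mathbb T_L$ by cubic blocks of $K^d$ cells. Two blocks are adjacent if they touch. Mark a block if it contains a site with $\delta(\gamma)\ge\delta_0$. Marks are independent, and the probability $p_K$ of being unmarked tends to 0 as $K\to\infty$.

There are at most $L^dC_d^{\,j}$ connected sets of $j$ blocks. Each is at least half unmarked with probability at most $2^jp_K^{j/2}$. Fix $K$ with $2C_d\sqrt{p_K}\le e^{-1}$. Put
$$n_0=\lfloor K^{-d}\min\{v(C_1\varepsilon),L\}\rfloor,$$
with $C_1$ chosen below. We may assume $n_0\ge1$. Outside an event of probability $2L^de^{-n_0}$, every connected set of at least $n_0$ blocks is at least half marked. Suppose that this holds and that, in the notation of Lemma 3.1, $\lambda\le\varepsilon$. We derive a contradiction.

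For a block $B$ put $f(B)=\max_B\psi^2$. Let $\mathcal U_t$ be the union of the components of $\{f>t\}$ that have at least $n_0$ blocks. Define
$$h(B)=\int_0^\infty 1_{\mathcal U_t}(B)\,dt\le f(B).$$
Each $\mathcal U_t$ is at least half marked. By Lemma 3.1 and Harnack's inequality,
$$\sum_Bh(B)\le2\sum_{B\text{ marked}}f(B)\le C\varepsilon.$$

Let $\mathcal S=\{f>h\}$. Every component of $\mathcal S$ has fewer than $n_0$ blocks. Otherwise, a block $B$ minimizing $f$ on that component would lie in $\mathcal U_t$ for all $t<f(B)$, which would give $h(B)=f(B)$. Also $\sum_{B\notin\mathcal S}f(B)\le C\varepsilon$.

Let $\chi$ be the minimum of 1 and the distance to the union of the blocks outside $\mathcal S$. Harnack's inequality gives
$$\|\chi\psi\|^2\ge1-C\varepsilon,\qquad\mathcal E_\omega[\chi\psi]=\lambda\|\chi\psi\|^2+\|\psi\nabla\chi\|^2\le C\varepsilon.$$
So the restriction $u$ of $\chi\psi$ to some component of $\mathcal S$ is nonzero and satisfies $\mathcal E_\omega[u]\le C_1\varepsilon\|u\|^2$, with $C_1$ independent of $n_0$. This component fits in a cube of side $L/3$, so it lifts to $\mathbb R^d$. It has fewer than $v(C_1\varepsilon)$ cells, a contradiction. ∎

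We also need the IMS formula. Choose $\chi\in C_c^\infty(B(0,L/4))$ with $\|\chi\|=1$ and $\|\nabla\chi\|\le C/L$, and put $\chi_y=\chi(\cdot-y)$. Then
$$\int\|\chi_yu\|^2dy=\|u\|^2,\qquad\int\mathcal E_\omega[\chi_yu]\,dy\le\mathcal E_\omega[u]+CL^{-2}\|u\|^2.\tag{3.1}$$

**Proof of (1.2).** For the upper bound, apply (3.1) with $L=C\varepsilon^{-1/2}$ to a pair with $\mathcal E_\omega[u]\le\frac\varepsilon2\|u\|^2$.

For the lower bound, let $u$ and $\omega$ attain $v=v(\varepsilon)$. Take a positive solution of $H_\omega\varphi=E_-\varphi$ on $\mathbb R^d$. Then $|\nabla\log\varphi|\le C$ and $\mathcal E_\omega[u]=\int\varphi^2|\nabla(u/\varphi)|^2$. Tile space by cubes of cells of side $r=\lfloor v^{1/d}\rfloor+1$. Each cube contains a cell on which $u$ vanishes, and $\varphi$ varies by a factor of at most $e^{Cr}$ on it. Poincaré's inequality for $u/\varphi$ yields $\|u\|^2\le e^{Cr}\mathcal E_\omega[u]$. Thus $r\ge c|\log\varepsilon|$.

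**The first inequality in (1.1).** Take an odd multiple $L\asymp\varepsilon^{-d}$ of $K$. Let $\mathcal Z$ be the union of the balls $B(x,L/3)$ over those $x$ with $\inf\sigma(H_{x,L})\le E_-+3\varepsilon$. By (3.1),
$$\mathcal E_\omega[u]\ge2\varepsilon\|u\|^2-3\varepsilon\|u\|_{\mathcal Z}^2.$$
So in any large box, a normalized Dirichlet eigenfunction with eigenvalue at most $E_-+\varepsilon$ has $\|u\|^2_{\mathcal Z}\ge1/3$. The number of these eigenfunctions is therefore at most $C$ times the volume of $\mathcal Z$ in the box. By Proposition 3.2,
$$N(E_-+\varepsilon/2)\le CL^{2d}e^{-cv(C\varepsilon)}.$$
The prefactor is absorbed using (1.2) and $d\ge2$.

**The second inequality in (1.1).** Let $u$ and $\omega^*$ attain $v=v(\varepsilon/2)$. We may take $\omega^*$ with entries in $\{a,b\}$. By minimality, the cells supporting $u$ form a connected set. So the translates of $u$ by $(v+1)\mathbb Z^d$ have disjoint supports.

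At most $Cv$ couplings affect $\mathcal E_\omega[u]$. If they all lie within $c\varepsilon$ of $\omega^*$, then $\mathcal E_\omega[u]\le\frac34\varepsilon\|u\|^2$. The min–max principle gives $N(E_-+\varepsilon)\ge(v+1)^{-d}\mu_*(c\varepsilon)^{Cv}$. ∎

## 4. The multiscale scheme

Let $\ell_0$ be a sufficiently large odd multiple of $K$. The constants $c,C$ in Sections 4 and 5 do not depend on $\ell_0$. Set
$$\alpha=40(d+10),\quad\ell_{j+1}=\ell_j^\alpha,\quad m_0=\ell_0^{-1/4},\quad m_{j+1}=m_j-8\ell_j^{-1/2},\quad I=[E_-,E_-+m_0^2].$$
Then $m_j\ge m_0/2$ for all $j$.

Call $H_{x,\ell_j}$ **good** at $E$ if $E$ is not in its spectrum and
$$\|e^\phi(H_{x,\ell_j}-E)^{-1}e^{-\phi}\|\le e^{\sqrt{\ell_j}}\quad\text{for every }m_j\text{-Lipschitz }\phi\text{ on }\mathbb T_{\ell_j}.$$
Let $p_j$ be the supremum over $E\in I$ of the probability of not being good.

**Proposition 4.1.** For every $j\ge0$, we have $p_j\le\ell_{j+1}^{-2d}$ and $p_{j+1}\le e^{-\ell_j}$.

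Fix $E\in I$ until the end of Section 5.

**The initial scale.** By Proposition 3.2 and (1.2), the event
$$H_{x,\ell_0}\ge E_-+3m_0^2\tag{4.1}$$
fails with probability at most $C\ell_0^de^{-c(\log\ell_0)^d}\le\ell_1^{-2d}$. On this event, for $A=H_{x,\ell_0}-E$ and $m_0$-Lipschitz $\phi$,
$$\operatorname{Re}\langle u,e^\phi Ae^{-\phi}u\rangle=\langle u,Au\rangle-\|u\nabla\phi\|^2\ge m_0^2\|u\|^2.$$
So $H_{x,\ell_0}$ is good, and $p_0\le\ell_1^{-2d}$.

**The basic weighted estimate.** Write
$$\ell=\ell_j,\quad L=\ell_{j+1},\quad m=m_j,\quad m'=m_{j+1},\quad\kappa=e^{2\sqrt\ell},\quad A=H_{0,L}-E.$$
The *standard cutoff* at $x$ and scale $\ell$ equals 1 on $B(x,\ell/4-2)$ and is supported in $B(x,\ell/4-1)$.

Suppose $H_{x,\ell}$ is good, and let $\chi$ be the standard cutoff. Apply the resolvent of $H_{x,\ell}$ to $A(\chi u)$, with $\phi=-m\operatorname{dist}(\cdot,x)$. By (2.2),
$$\|u\|_{Q_x}\le Ce^{\sqrt\ell}\Big(\|e^{-m|\cdot-x|}Au\|_{B(x,\ell/4)}+e^{-m\ell/4}\|u\|_{B(x,\ell/4)}\Big).\tag{4.2}$$

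Let $\mathcal B\subset\mathbb T_L$ be a union of cells that includes every $Q_x$ for which $H_{x,\ell}$ is not good. Multiply (4.2) by $e^{\phi(x)}$ and sum over the remaining cells. Since $(m-m')\ell/4=2\sqrt\ell$ and $CL^de^{-\sqrt\ell}\le\frac12$, we obtain
$$\|e^\phi u\|\le\kappa\|e^\phi Au\|+2\|e^\phi u\|_{\mathcal B}\quad\text{for all }u\in H^2(\mathbb T_L)\text{ and }m'\text{-Lipschitz }\phi.\tag{4.3}$$
In particular, if $\mathcal B$ is empty, then $H_{0,L}$ is good and $\|A^{-1}\|\le\kappa$.

**Local positivity.** Call $H_{\gamma,\ell_0}$ **perfect** if (4.1) holds. Call $H_{\gamma,\ell_{i+1}}$ perfect if $H_{\gamma,\ell_i}$ is perfect and all operators of scale $\ell_i$ formed inside the torus of $H_{\gamma,\ell_{i+1}}$ are good. Perfect operators are good. If $p_i\le\ell_{i+1}^{-2d}$ for $i<j$, a union bound gives
$$\mathbb P(H_{\gamma,\ell_j}\text{ is not perfect})\le3\ell_1^{-d}.\tag{4.4}$$

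**Lemma 4.2.** Suppose $H_{\gamma,\ell}$, formed inside $\mathbb T_L$, is perfect. Let $T$ be self-adjoint with $\|T\|\le1$, and suppose it annihilates functions supported in $B(\gamma,\ell/3)$. Suppose $G=(A+T)^{-1}$ exists and $\|G\|\le\kappa^6$. Then, for $g\in L^2$ supported in $B(\gamma,r_0)$,
$$\langle g,Gg\rangle\ge c\|g\|_{-1}^2,\qquad\|Gg\|\le\ell_0\|g\|_{-1}.$$

*Proof.* Put $G_i=(H_{\gamma,\ell_i}-E)^{-1}$ for $i\le j$ and $G_{j+1}=G$. Then $\|G_{i+1}\|\le e^{12\sqrt{\ell_i}}$ for $i\le j$. Let $u_i=G_ig$.

By (4.1), $cm_0^2(1-\Delta)\le H_{\gamma,\ell_0}-E\le C(1-\Delta)$. Hence
$$\langle g,u_0\rangle\ge c\|g\|_{-1}^2,\qquad\|u_0\|\le C\sqrt{\ell_0}\,\|g\|_{-1}.$$

Let $\chi_i$ be the standard cutoff at $\gamma$ and scale $\ell_i$, with shell $\Sigma_i$. For $h$ supported in $\Sigma_i$, goodness and Caccioppoli's inequality give
$$\|G_ih\|_{H^1(B(\gamma,r_0+1))}\le Ce^{\sqrt{\ell_i}-m_i\ell_i/4}\|h\|.$$
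By duality, $\|u_i\|_{\Sigma_i}\le Ce^{\sqrt{\ell_i}-m_i\ell_i/4}\|g\|_{-1}$. Now $u_{i+1}-\chi_iu_i=G_{i+1}[\Delta,\chi_i]u_i$, and $m_i\ell_i\ge\frac12\ell_i^{3/4}$. Therefore
$$\|u_{i+1}-\chi_iu_i\|_{H^1}\le e^{-\sqrt{\ell_i}}\|g\|_{-1}.$$
Summing these errors proves both claims. ∎

## 5. The inductive step

Assume $p_i\le\ell_{i+1}^{-2d}$ for $i\le j$. We prove $p_{j+1}\le e^{-\ell}$. Since $e^{-\ell}\le\ell_{j+2}^{-2d}$, this proves Proposition 4.1. Set
$$n=\ell^{d+10},\qquad w=\ell^3,\qquad s=n^8,\qquad R=n^{10},\qquad\Lambda=e^\ell,\qquad\theta=e^{-n^7}.$$
Thus $L=n^{40}$.

### 5.1. Free sites

For each $\gamma\in\ell\mathbb Z^d/L\mathbb Z^d$, generate $\omega_\gamma$ as follows. Take three independent samples $t_{\gamma,1},t_{\gamma,2},t_{\gamma,3}$ of $\mu$ and an independent uniform *selector* $\xi_\gamma\in\{1,2,3\}$. Set $\omega_\gamma=t_{\gamma,\xi_\gamma}$. Each $H_{x,\ell}$ involves exactly one selector.

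Call $x$ a *defect* if $H_{x,\ell}$ is not good for some value of its selector. Call $\gamma\in\ell\mathbb Z^d/L\mathbb Z^d$ *free* if its three samples satisfy (2.1) and $H_{\gamma,\ell}$ is perfect for all three values. Neither notion depends on the selectors.

Defect events at mutual sup-distance at least $\ell$ are independent. The probability that there are $\ell$ such defects is at most $(3L^dp_j)^\ell\le e^{-2\ell}$. Sites of the sublattice are free independently, with probability at least $c$ by (4.4). Hence, outside an event of probability $2e^{-2\ell}$:

- the union $\mathcal B$ of the defect cells is covered by $\ell$ cubes of side $2\ell$;
- every ball of radius $\ell^2$ contains a free site.

Fix all variables except the selectors so that these two properties hold. Then (4.3) holds for every choice of selectors. We may assume $\mathcal B\ne\emptyset$. Put
$$X_r=\{x:\operatorname{dist}(x,\mathcal B)>r\},\qquad S_r=\{\gamma\text{ free}:B(\gamma,r_0)\subset X_r\}.$$
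Fix the selectors outside $S_R$ as well. The remaining variable $\xi$ is uniform on $\{1,2,3\}^{S_R}$. We write $A_\xi$ for $A$.

### 5.2. Reduction to a matrix

Subdivide $\mathcal B$ into cubes of a sufficiently small constant side. Let $P$ be the orthogonal projection onto the span of their indicator functions. Its rank $k$ is at most $\ell^{d+2}$.

**Lemma 5.1.** There is $\tau\in[\frac12,1]$ such that $G_\xi=(A_\xi+\tau P)^{-1}$ satisfies $\|G_\xi\|\le\kappa^6$ for every $\xi$.

*Proof.* By Poincaré's inequality and $\|\nabla u\|\le C(\|u\|+\|A_\xi u\|)$, a small enough side gives
$$\|u\|_{\mathcal B}\le\|Pu\|+\tfrac14(\|u\|+\|A_\xi u\|).$$
Together with (4.3), this yields $\|u\|\le3\kappa\|A_\xi u\|+4\|Pu\|$.

First take $\xi=\mathbf 1$. A normalized eigenfunction of $A_{\mathbf 1}+\tau P$ with eigenvalue in $[-\kappa^{-3},\kappa^{-3}]$ must have $\|Pu\|\ge1/(4\kappa)$. The analytic eigenvalue branches are nondecreasing in $\tau$, with derivative $\|Pu\|^2$. So each branch lies in this window for a set of $\tau$ of measure at most $32/\kappa$. At most $CL^d$ branches enter the window. Hence some $\tau\in[\frac12,1]$ gives $\|G_{\mathbf 1}\|\le\kappa^3$.

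For general $\xi$, let $g=(A_\xi+\tau P)u$. Let $\chi=1$ outside $X_{R/2}$ and $\chi=0$ on $X_{R/2+1}$, and let $\Sigma$ be its shell. Then
$$\begin{aligned}\|u\|&\le\kappa\|g\|+(\kappa+2)\|u\|_{\mathcal B},\\ \|u\|_{\mathcal B}&\le\|\chi u\|\le C\kappa^3(\|g\|+\|u\|_\Sigma),\\ \|u\|_\Sigma&\le\kappa\|g\|+C\kappa e^{-m'R/2}\|u\|.\end{aligned}$$
The first and third lines are (4.3), with $\phi=0$ and $\phi=-m'\operatorname{dist}(\cdot,\Sigma)$ respectively. The second uses $A_\xi\chi u=A_{\mathbf 1}\chi u$ and (2.2). Together they give $\|u\|\le C\kappa^5\|g\|$. ∎

On $\operatorname{Ran}P$ define the symmetric matrix $M(\xi)=\tau^{-1}-PG_\xi P$. For $f\in\operatorname{Ran}P$ put $\psi_\xi=G_\xi f$. Direct computation gives
$$A_\xi\psi_\xi=\tau M(\xi)f,\qquad A_\xi^{-1}=G_\xi+G_\xi PM(\xi)^{-1}PG_\xi,\tag{5.1}$$
the second identity holding whenever $M(\xi)$ is invertible. In particular, $A_\xi\psi_\xi=0$ outside $\mathcal B$.

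Write $M[f]=\langle f,Mf\rangle$. With $U=A_{\xi'}-A_\xi$, the resolvent identity gives
$$\psi_{\xi'}=\psi_\xi-G_{\xi'}U\psi_\xi,\qquad M(\xi')[f]-M(\xi)[f]=\langle\psi_\xi,U\psi_\xi\rangle-\langle U\psi_\xi,G_{\xi'}U\psi_\xi\rangle.\tag{5.2}$$

From now on, a *radius* is a multiple of $w$ in $[R,4R]$. Let $\xi^r$ be $\xi$ with its entries on $S_r$ replaced by 1. Let $\mathcal F_r$ be the $\sigma$-algebra generated by $\xi^r$; it increases with $r$. Define the $\mathcal F_r$-measurable matrices
$$M_r=M(\xi^r),\qquad D_r[f]=\|G_{\xi^r}f\|_{X_r}^2+e^{-n^{15}-r}\|f\|^2.$$
They satisfy $e^{-2n^{15}}\le D_r\le\Lambda$.

The matrix $D_r$ bounds the influence of the selectors in $S_r$. Indeed, if $\xi$ and $\xi'$ agree outside $S_r$, then (5.2) gives
$$\|\psi_{\xi'}\|_{X_r}\le C\kappa^6\|\psi_\xi\|_{X_r},\qquad\pm(M(\xi')-M_r)\le\Lambda D_r.\tag{5.3}$$

Next, take $\chi=1$ on $X_{r+2}$ and $\chi=0$ outside $X_{r+1}$. Apply (4.3) to $\chi\psi_\xi$, with $\phi=m'\operatorname{dist}(\cdot,\mathcal B)$. For radii $r'>r$ this gives $\|\psi_\xi\|_{X_{r'}}\le C\kappa e^{-m'(r'-r)}\|\psi_\xi\|_{X_r}$. Combining this with (5.3),
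$$D_{r'}\le e^{-(r'-r)/\ell}D_r,\qquad\text{and in particular}\qquad D_{r+s}\le\theta D_r.\tag{5.4}$$

### 5.3. Counting resonances

For symmetric $M$ and $D>0$, let $\mathsf n(M,D)$ be the number of eigenvalues of $D^{-1/2}MD^{-1/2}$ in $[-1,1]$. This equals $k$, minus the number of positive eigenvalues of $M-D$, minus the number of negative eigenvalues of $M+D$. By the min–max principle,
$$\pm(M-M')\le D-D'\quad\Longrightarrow\quad\mathsf n(M',D')\le\mathsf n(M,D).\tag{5.5}$$

Put $k_r=\mathsf n(M_r,2\Lambda D_r)$. By (5.3)–(5.5),
$$k_r\le\mathsf n(M_r,\theta^{-1}\Lambda D_r)\le k_{r-s}.\tag{5.6}$$
If $k_r=0$ for some radius $r$, then $\mathsf n(M(\xi),\Lambda D_r)=0$. Hence $\|M(\xi)^{-1}\|\le e^{2n^{15}}$, and (5.1) gives
$$\|A_\xi^{-1}\|\le e^{3n^{15}}.\tag{5.7}$$

Call a radius $r<4R$ *slow* if $D_{r+w}\ge e^{-n^6}D_r$, and *fast* otherwise. For $R+s\le r\le4R-s$ define the disjoint, $\mathcal F_{r+s}$-measurable events
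$$\mathrm{Stuck}_r=\{r\text{ is slow and }k_{r+s}=k_{r-s}>0\},\qquad\mathrm{Drop}_r=\{k_{r+s}<k_{r-s}\}.$$

The next lemma replaces monotonicity and Sperner's lemma.

**Lemma 5.2.** $\mathbb P(\mathrm{Stuck}_r\mid\mathcal F_r)\le\ell^5\,\mathbb P(\mathrm{Drop}_r\mid\mathcal F_r)$.

*Proof.* Fix $\xi^r$. We may assume $k_r=k_{r-s}>0$, since otherwise $\mathrm{Stuck}_r$ cannot occur. Choose $f$, depending only on $\xi^r$, such that
$$M_rf=\nu D_rf,\qquad|\nu|\le2\Lambda,\qquad D_r[f]=1.$$
For $\gamma\in S_r$ put
$$F(\xi)=M(\xi)[f],\qquad Y_\gamma(\xi)=\|V_\gamma\psi_\xi\|_{-1}^2,\qquad Z(\xi)=\sum_{\gamma\in S_r}Y_\gamma(\xi).$$

*Step 1: if $\xi\notin\mathrm{Drop}_r$, then $|F(\xi)|\le21\Lambda\theta$.*

By (5.3)–(5.6),
$$\mathsf n\big(M(\xi),\tfrac{\Lambda}{2\theta}D_r\big)\le\mathsf n\big(M_r,\tfrac\Lambda\theta D_r\big)=k_{r+s}\le\mathsf n\big(M(\xi),3\Lambda\theta D_r\big).$$
So $T=D_r^{-1/2}M(\xi)D_r^{-1/2}$ has no eigenvalue with modulus in $(3\Lambda\theta,\ \Lambda/(2\theta)]$. Consequently $|T|\le3\Lambda\theta+(2\theta/\Lambda)T^2$. The unit vector $e=D_r^{1/2}f$ satisfies $\|Te\|\le3\Lambda$, by (5.3). Since $F(\xi)=\langle e,Te\rangle$, the claim follows.

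*Step 2: $\|f\|\le e^{n^{14}}$.*

Let $\psi=\psi_{\xi^r}$ and $A=A_{\xi^r}$. Then
$$\|\psi\|_{X_r}\le1,\qquad\|A\psi\|\le2\Lambda\|D_rf\|\le\Lambda^2.$$
Since $f=A\psi+\tau P\psi$, it suffices to bound $\|\psi\|$. By (4.3), either $\|\psi\|\le2\kappa\Lambda^2$ and we are done, or some cell $\Theta\subset\mathcal B$ has $\|\psi\|_\Theta\ge\|\psi\|/L$.

The complement of $X_{4R+1}$ is covered by $\ell$ balls of radius $5R$. So $X_r$ contains a unit ball within distance $12\ell R$ of $\Theta$. Apply (UC) with $J=13\ell R$. Since $J^{4/3}\log J$ is much smaller than $n^{14}$, we obtain $\|\psi\|\le(1+\Lambda^2)e^{n^{14}/2}$.

*Step 3: if $r$ is slow for $\xi$, then $Z(\xi)\ge\theta^{1/4}$.*

We have $D_{r+w}[f]\ge e^{-n^6}$. By Step 2, the second term in the definition of $D_{r+w}[f]$ is at most $\frac12e^{-n^6}$. Therefore (5.3) gives
$$\|\psi_\xi\|_{X_{r+w}}\ge e^{-n^6},\qquad\|\psi_\xi\|_{X_r}\le\Lambda.$$
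Choose a cell $\Theta$ meeting $X_{r+w}$ with $\|\psi_\xi\|_\Theta\ge e^{-2n^6}$. Choose a free site $\gamma$ whose distance from the centre of $\Theta$ lies between $\ell^2$ and $3\ell^2$.

Since $w=\ell^3$, the ball $B(\gamma,40\ell^2)$ lies in $X_r$. Thus $\gamma\in S_r$, and $A_\xi\psi_\xi=0$ on that ball. By (UC) with $J=4\ell^2$,
$$\|\psi_\xi\|_{\gamma+B_*}\ge e^{-Cn^6\log\ell}.$$
Lemma 2.1, applied to $\psi_\xi/\Lambda$, gives $Y_\gamma(\xi)\ge e^{-Cn^6\log\ell}\ge\theta^{1/4}$.

*Step 4: changing one selector.*

Suppose $\xi$ and $\xi'$ differ only at $\gamma\in S_r$. Lemma 4.2 applies to every $G_\xi$ at $\gamma$. With (5.2), it gives $\|\psi_{\xi'}-\psi_\xi\|^2\le C\ell^2Y_\gamma(\xi)$. Since $\sum_{\gamma'}\|V_{\gamma'}h\|_{-1}^2\le C\|h\|^2$, it follows that
$$Y_\gamma(\xi')\le C\ell^2Y_\gamma(\xi),\qquad Z(\xi')\le C\ell^2Z(\xi).\tag{5.8}$$
The same holds with $\xi$ and $\xi'$ interchanged.

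Let $\xi^{(i)}$ be $\xi$ with the selector at $\gamma$ set to $i$, and put $h_i=t_{\gamma,i}-t_{\gamma,2}$. By (5.2) and the positivity in Lemma 4.2,
$$F(\xi^{(i)})\le F(\xi^{(2)})+h_i\langle\psi_{\xi^{(2)}},V_\gamma\psi_{\xi^{(2)}}\rangle-c\,h_i^2\,Y_\gamma(\xi^{(2)}),\qquad i=1,3.$$
Here $h_1\le-\delta_0$ and $h_3\ge\delta_0$. Take the convex combination of the two inequalities that cancels the linear term. Using (5.8), we get
$$\max_i|F(\xi^{(i)})|\ge c\,Y_\gamma(\xi^{(2)})\ge c\,\ell^{-2}Y_\gamma(\xi).\tag{5.9}$$

*Step 5: double counting.*

Let $\xi\in\mathrm{Stuck}_r$. Call $\gamma\in S_r$ *active* if $Y_\gamma(\xi)\ge\theta^{1/2}$. By Step 3, the active sites carry at least half of $Z(\xi)$.

By (5.9) and Step 1, for each active $\gamma$ there is $\xi'\in\mathrm{Drop}_r$ differing from $\xi$ only at $\gamma$. Send mass $Y_\gamma(\xi)/Z(\xi)$ from $\xi$ to $\xi'$. Each point of $\mathrm{Stuck}_r$ sends total mass at least $\frac12$.

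By (5.8), the mass sent is at most $C\ell^4Y_\gamma(\xi')/Z(\xi')$. Each pair $(\xi',\gamma)$ is used by at most two points $\xi$. So each point of $\mathrm{Drop}_r$ receives total mass at most $C\ell^4$. Since $\xi$ is uniform, the lemma follows. ∎

**Lemma 5.3.** The bound (5.7) fails with probability at most $e^{-2\ell}$.

*Proof.* By (5.4), $D_r$ decreases along the radii. Each fast radius lowers $\log\det D_r$ by at least $n^6$. The total decrease is at most $3kn^{15}$. So there are at most $3kn^9$ fast radii.

For $0\le i<s/w$, consider the progression
$$r_t=R+iw+(2t-1)s,\qquad1\le t\le n^2.$$
These progressions are disjoint. For each $\xi$, one of them therefore has at most $3kwn\le n^2/4$ fast radii. By (5.6), each progression has at most $k$ drops. If (5.7) fails, then every $k_r$ is positive. In that case $\mathrm{Stuck}_{r_t}$ occurs at least $n^2/2$ times along some progression.

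For a fixed progression, put
$$\Pi=\prod_{t=1}^{n^2}\Big(1+\ell^{-6}1_{\mathrm{Stuck}_{r_t}}-\tfrac121_{\mathrm{Drop}_{r_t}}\Big).$$
The $t$-th factor is $\mathcal F_{r_t+s}$-measurable. By Lemma 5.2, its conditional expectation given $\mathcal F_{r_t}$ is at most 1. Hence $\mathbb E\Pi\le1$.

If there are at least $n^2/2$ stuck steps, then $\Pi\ge2^{-k}(1+\ell^{-6})^{n^2/2}\ge e^n$. By Markov's inequality and a union bound over $i$, the failure probability is at most $n^8e^{-n}\le e^{-2\ell}$. ∎

### 5.4. From the norm bound to decay

It remains to show that (5.7) implies that $H_{0,L}$ is good. Let $\phi$ be $m'$-Lipschitz, and put $\varrho=n^{16}$.

Cover the complement of $X_{2\varrho}$ by $\ell$ open balls of radius $3\varrho$. Their images under $\phi$ are intervals of total length at most $6\ell\varrho$. Define $h$ by $h(0)=0$, with $h'=0$ on these intervals and $h'=1$ elsewhere. Put
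$$\phi_0=h\circ\phi,\qquad\phi_1=\phi_0+m'\big(\varrho-|\operatorname{dist}(\cdot,\mathcal B)-\varrho|\big)_+.$$
The function $\phi_0$ is constant on each ball. Hence $\phi_1$ is $m'$-Lipschitz. Also $|\phi_1-\phi|\le7\ell\varrho$.

Take $\chi=1$ outside $X_\varrho$ and $\chi=0$ on $X_{\varrho+1}$. Apply (5.7) to $\chi e^{\phi_0}u$, noting that $\phi_0$ is locally constant near $\operatorname{supp}\chi$. By (2.2),
$$\|e^{\phi_1}u\|_{\mathcal B}\le\|\chi e^{\phi_0}u\|\le Ce^{3n^{15}}\big(\|e^{\phi_1}Au\|+e^{-m'\varrho}\|e^{\phi_1}u\|\big).$$
Insert this into (4.3). Since $m'\varrho\ge n^{16}/\ell$, the last term is absorbed. This gives $\|e^{\phi_1}u\|\le e^{4n^{15}}\|e^{\phi_1}Au\|$. Therefore
$$\|e^\phi A^{-1}e^{-\phi}\|\le e^{4n^{15}+14\ell\varrho}\le e^{n^{20}}=e^{\sqrt L}.$$

Thus $p_{j+1}\le3e^{-2\ell}\le e^{-\ell}$, and Proposition 4.1 is proved. ∎

## 6. Proof of Theorem 1

Take $\varepsilon_0=m_0^2/2$. The passage from fixed energy to all energies adapts an argument of [ETV].

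For $j\ge2$ put $L=\ell_j$, $\ell=\ell_{j-1}$ and $\eta=e^{-\ell/8}$. Let $\mathcal G_j$ be the event that both of the following hold.

(i) The set of $E\in I$ at which $H_{0,L}$ is not good has measure less than $\eta^3$.

(ii) For every eigenvalue $E'\in I$ of $H_{0,L}$, and every $y\in\mathbb Z^d$ with $L^2/2\le|y|\le2\ell_{j+1}^2$, the operator $H_{y,\ell}$ is good at $E'$.

For (i), use Fubini's theorem and Markov's inequality. For (ii), note that $H_{0,L}$ has at most $CL^d$ eigenvalues in $I$ and is independent of these $H_{y,\ell}$. Proposition 4.1 gives
$$\mathbb P(\mathcal G_j^c)\le\eta^{-3}e^{-\ell}+CL^d\ell_{j+1}^{2d}e^{-\ell_{j-2}}\le e^{-\ell_{j-2}/2}.$$

**Claim.** On $\mathcal G_j$, let $E\in I_0$ and $\ell_j^2\le|x|<\ell_{j+1}^2$. Every solution of $H_\omega\psi=E\psi$ satisfies
$$\|\psi\|_{Q_0}\le C\eta\|\psi\|_{B(0,L)}\qquad\text{or}\qquad\|\psi\|_{Q_x}\le e^{-m_0|x|/30}\|\psi\|_{B(0,2|x|)}.\tag{6.1}$$

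*Proof.* Suppose first that $\operatorname{dist}(E,\sigma(H_{0,L}))>2\eta$. By (i), $H_{0,L}$ is good at some $E'\in[E,E+\eta^3]$. Its resolvents at $E$ and $E'$ differ in norm by at most $\eta$. Hence $\|1_{Q_0}(H_{0,L}-E)^{-1}1_\Sigma\|\le2\eta$, where $\Sigma$ is the shell of the standard cutoff at $0$ and scale $L$. With (2.2), this gives the first alternative.

Otherwise, an eigenvalue $E'\in I$ lies within $2\eta$ of $E$. We have $2\eta e^{\sqrt\ell}\le\frac12$. By a Neumann series, the operators in (ii) satisfy the goodness bound at $E$, up to a factor 2. For these $y$, (4.2) gives
$$\|\psi\|_{Q_y}\le e^{-m_0\ell/10}\max_{|y'-y|\le\ell}\|\psi\|_{Q_{y'}}.$$
Iterating $\lfloor|x|/(2\ell)\rfloor$ times, starting from $x$, gives the second alternative. ∎

**Part 1.** By Borel–Cantelli, almost surely, for each $z\in\mathbb Z^d$ the translate of $\mathcal G_j$ by $z$ holds for all large $j$. Let $\psi\neq0$ be a polynomially bounded solution with $E\in I_0$. Take as origin a cell on which $\psi$ does not vanish identically. The first alternative in (6.1) fails for large $j$. So $\|\psi\|_{Q_x}\le C_\psi e^{-m_0|x|/40}$.

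Spectrally almost every energy has a nonzero polynomially bounded solution [S]. Thus spectrally almost every energy in $I_0$ is an eigenvalue, and the spectrum there is pure point.

**Part 2.** Let $(\psi_i)$ be an orthonormal eigenbasis of $\operatorname{Ran}1_{I_0}(H_\omega)$. By stationarity we may take $y=0$. The supremum in Theorem 1 is at most $\sum_i\|\psi_i\|_{Q_0}\|\psi_i\|_{Q_x}$. This sum is always at most $C$.

Let $\ell_j^2\le|x|<\ell_{j+1}^2$. On $\mathcal G_j$, (6.1) bounds the sum by
$$C\eta\sum_i\|\psi_i\|^2_{B(0,2|x|)}\le C\eta|x|^d.$$
Its expectation is therefore at most $C\eta|x|^d+Ce^{-\ell_{j-2}/2}$. Since $\ell_{j-2}\ge|x|^{1/(2\alpha^3)}$, the assertion holds with $\zeta=1/(3\alpha^3)$. ∎

## 7. Proof of Theorem 3

**(a)** By Theorem 2, it suffices to show $v(\varepsilon)\ge c\varepsilon^{-d/2}$. Let $u$ and $\omega$ attain $v(\varepsilon)$, with entries in $\{a,b\}$. Split $\mathcal E_\omega=\sum_\gamma\mathcal E_\gamma$ into Neumann forms on the cells. Up to translation, only two such forms occur.

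Their ground states are even in each coordinate. They therefore extend by reflection to continuous, positive, periodic solutions for a constant configuration. Hence $\mathcal E_\gamma\ge0$, as in [KN1].

Let $u_\gamma$ be the projection of $u|_{Q_\gamma}$ onto the kernel of $\mathcal E_\gamma$, which has dimension 0 or 1. The spectral gaps of the two forms give
$$\|u-u_\gamma\|^2_{H^1(Q_\gamma)}\le C\mathcal E_\gamma[u].$$
By symmetry, $u_\gamma$ takes the same value $g(\gamma)$ at all vertices of $Q_\gamma$. Moreover $|g(\gamma)|\asymp\|u_\gamma\|$.

Suppose $Q_\gamma$ and $Q_{\gamma'}$ share a face. By the trace theorem, the squared $L^2$ norm of $u_\gamma-u_{\gamma'}$ on that face is at most $C(\mathcal E_\gamma[u]+\mathcal E_{\gamma'}[u])$. Up to translation, this difference lies in one of finitely many finite-dimensional spaces of continuous functions. Evaluation at a vertex is bounded on these spaces. So $|g(\gamma)-g(\gamma')|^2$ obeys the same bound.

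For small $\varepsilon$, it follows that $g\neq0$ and
$$\sum_{|\gamma-\gamma'|=1}|g(\gamma)-g(\gamma')|^2\le C\varepsilon\sum_\gamma g(\gamma)^2.$$
The support of $g$ has at most $v(\varepsilon)$ points. The Faber–Krahn inequality on $\mathbb Z^d$ gives $v(\varepsilon)\ge c\varepsilon^{-d/2}$.

**(b)** Let $\varphi>0$ be the Neumann ground state of $-\partial_t^2+t$ on $[-\frac12,\frac12]$, with eigenvalue $e_*$. By reflection and concavity, the Neumann operator $-\partial_t^2+\lambda t$ is at least $e_*$ for $|\lambda|\le1$. Applying this along coordinate lines gives, for every configuration,
$$\langle u,H_\omega u\rangle\ge qe_*\|u\|^2+\sum_{i>q}\|\partial_iu\|^2.\tag{7.1}$$

We have $\varphi''=(t-e_*)\varphi$ and $\varphi'(\pm\frac12)=0$. So $\varphi'$ first decreases and then increases, and it is negative in the interior. Hence $\vartheta=\varphi(\frac12)/\varphi(-\frac12)<1$.

Define $\Phi(t)=\vartheta^{\,l-1}\varphi(t-l)$ for $|t-l|\le\frac12$ and integers $l\ge1$. Extend it evenly about $t=\frac12$. Then $\Phi$ is $C^1$ and decays exponentially.

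Take $\omega^{(i)}_\gamma=1$ if $\gamma_i\ge1$, and $\omega^{(i)}_\gamma=-1$ otherwise. Then $\prod_{i\le q}\Phi(x_i)$ solves $H_\omega\psi=qe_*\psi$. Cut it off at $|x_i|\approx C|\log\varepsilon|$ for $i\le q$. Multiply it by a bump of width $C\varepsilon^{-1/2}$ in the other variables. Together with (7.1), this shows that $E_-=qe_*$ and
$$v(\varepsilon)\le C|\log\varepsilon|^q\,\varepsilon^{-(d-q)/2}.$$

If $q<d$, each $(d-q)$-dimensional coordinate slice of a union of $v$ cells has measure at most $v$. The Faber–Krahn inequality on the slices and (7.1) give $v(\varepsilon)\ge c\varepsilon^{-(d-q)/2}$. If $q=d$, the matching lower bound is (1.2). Both assertions now follow from (1.1).

**(c)** We use the example of [KN1, §3]. After rescaling $V$ and absorbing a periodic term into $W$, we may suppose $\operatorname{supp}\mu=\{0,1\}$.

Take $W=0$ and $V=\Delta\varphi/\varphi$, where $\varphi$ is smooth, positive, nonconstant and equal to 1 outside $B(0,\frac14)$. Then
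$$\varphi_\omega=\prod_\gamma\varphi(\cdot-\gamma)^{\omega_\gamma}$$
solves $H_\omega\varphi_\omega=0$, and $c\le\varphi_\omega\le C$. Thus $E_-=0$, and multiplication by $\varphi_\omega$ conjugates $H_\omega$ to the uniformly elliptic operator $-\varphi_\omega^{-2}\operatorname{div}(\varphi_\omega^2\nabla\,\cdot)$.

The Gaussian lower bound for such operators [SC] gives $e^{-tH_\omega}(x,y)\ge ct^{-d/2}$ for $|x-y|\le2\sqrt t$. Taking $t=|x|^2$ with $|x|$ large,
$$\big\|1_{Q_x}e^{-tH_\omega}1_{[0,\varepsilon_0]}(H_\omega)1_{Q_0}\big\|\ge c|x|^{-d}-e^{-\varepsilon_0|x|^2}.$$
This is incompatible with Theorem 1(2). ∎
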